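# A linear order whose degree spectrum is the nonzero degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a scattered linear order that has no computable copy but has a copy computable from every noncomputable set, uniformly. This answers Downey's question whether the Slaman–Wehner theorem holds for linear orders. We also show that the nonlow degrees form the spectrum of a linear order, as do the degrees not below any given low c.e. degree.

## 1. Introduction

A *copy* of a countably infinite structure is an isomorphic structure with universe $\omega$. The *spectrum* $\mathrm{Spec}(L)$ of an infinite linear order $L$ is the set of Turing degrees that compute a copy of $L$. By Knight [Kn], this is also the set of degrees of copies of $L$.

Slaman [Sl] and Wehner [W] constructed structures whose spectrum is exactly the nonzero degrees. Downey asked whether such a structure can be a linear order (see [M, CH]).

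### Previous results

- Jockusch and Soare [JS] showed that every nonzero c.e. degree contains a linear order with no computable copy.
- R. Miller [M] built a single linear order whose spectrum contains every nonzero $\Delta^0_2$ degree but not $\mathbf 0$. Downey observed that its spectrum contains all hyperimmune degrees (see [GKLT]).
- Frolov, Harizanov, Kalimullin, Kudinov and Miller [FHKKM] realized the non-low$_n$ degrees as the spectrum of a linear order for each $n\ge2$. The cases $n=1$ (the nonlow degrees) and $n=0$ (Downey's question) remained open.
- Greenberg, Montalbán and Slaman [GMS] realized the non-hyperarithmetic degrees as the spectrum of a linear order.

In October 2026, Crittenden and Harrison-Trainor [CH] answered the corresponding question for torsion-free abelian groups. They record the case of linear orders as still unsolved, with [M] as the best progress.

### New results

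Write $\zeta$ and $\eta$ for the order types of $\mathbb Z$ and $\mathbb Q$, and $\rho^*$ for the reverse of $\rho$.

**Theorem A.** *There are a linear order $L$ with no computable copy and a Turing functional $\Phi$ such that $\Phi^X$ is a copy of $L$ for every noncomputable $X$. Hence $\mathrm{Spec}(L)=\{\mathbf x:\mathbf x>\mathbf 0\}$. The order has the form*

$$L=\sum_{e\in\omega}\bigl((2e+1)+\zeta+\lambda_e+\rho_e^*+\zeta\bigr),\tag{1}$$

*where each of $\lambda_e,\rho_e$ is a positive even integer or $\omega$, and at least one of the two is $\omega$.*

A *block* of a linear order is an equivalence class of the relation "there are finitely many points between $x$ and $y$". The order (1) is scattered, and its blocks are arranged in type $\omega$. Infinitely many blocks are necessary, since an order with finitely many blocks has a computable copy.

**Theorem B.** *For every $n\ge0$ there is a linear order with spectrum $\{\mathbf x:\mathbf x^{(n)}>\mathbf 0^{(n)}\}$. In particular, the nonlow degrees form the spectrum of a linear order.*

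The new cases are $n=0$ and $n=1$.

**Theorem C.** *For every low c.e. degree $\mathbf c$ there is a linear order of the form (1) with spectrum $\{\mathbf x:\mathbf x\not\le\mathbf c\}$.*

For general structures, these spectra were realized by Kalimullin [Ka].

### The method

Parts of our argument resemble two devices from Cholak and Epstein's work on the lattice of c.e. sets [CE].

1. *Oversupply and pigeonhole* [CE, §3]. Wait for so many witnesses that, however the opponent distributes them among finitely many states, one state is overfull and a move is available.
2. *Permission from a failed prediction* [CE, §§4–5], which they credit to Downey, Jockusch and Schupp [DJS]. The history of the construction defines an effective prediction about the oracle. The construction is arranged so that an error in the prediction supplies the permission it needs.

Here the witnesses are the points of an opposing order. There are two states: left of a fixed point $b$, and right of $b$. Suppose our own order has $N$ points. We insert new points near one of its two ends, and a bit of the oracle chooses the end. When the opposing order exceeds $2N$ points, one side of $b$ has at least $N$ points. This lets us freeze $N$ points at the corresponding end of our order. For one of the two values of the bit, all our old points are then frozen.

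The opponent's moves thus define a computable prediction of the oracle, and each error freezes all our old points. This requires only that the oracle be noncomputable. The oracle need not be approximable or compute a fast-growing function. Moreover, the oracle affects which points are frozen but not how many, so the final order type is independent of it.

The use of separators, of $\Pi^0_2$ guesses at their location, and of a watched point in the opposing interval comes from [JS] and [M]. The use of oracle bits to escape a computable opponent goes back to [Sl] and [W]. The proof of Theorem A is self-contained.

## 2. Orders built from a schedule

Put $N_s=2^{s+1}$ for $s\ge0$. *Stages* are positive integers. A *schedule* is a sequence $(l_s,r_s,n_s)_{s\ge1}$ with

$$l_s,r_s\in\{N_0,\dots,N_{s-1}\},\qquad n_s\in\omega .$$

Note that $l_s+r_s\le N_s$. The *limits* of the schedule are

$$\lambda=\liminf_s l_s,\qquad \rho=\liminf_s r_s .$$

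Each is a positive even integer or $\omega$.

Given a schedule and $X\in2^\omega$, we define linear orders $F_s$ on $\{0,\dots,N_s-1\}$. Let $F_1$ be the usual order on four points. At stage $s$, form $F_{s+1}$ by inserting the $N_s$ new points into $F_s$ as a single interval, in their natural order. The interval is placed

- immediately before the last $r_s$ points of $F_s$, if $X(n_s)=0$;
- immediately after the first $l_s$ points of $F_s$, if $X(n_s)=1$.

Let $A^X=\bigcup_sF_s$. This is a linear order on $\omega$, computable uniformly from $X$ and the schedule.

Call a stage $u$

- *$0$-good* if $l_s\ge N_u$ and $r_s\ge r_u$ for all $s>u$;
- *$1$-good* if $l_s\ge l_u$ and $r_s\ge N_u$ for all $s>u$.

These notions depend only on the schedule.

**Lemma 1.** *If infinitely many stages $u$ are $X(n_u)$-good, then $A^X\cong\lambda+\rho^*$.*

*Proof.* Put $\bar l_s=\min_{t\ge s}l_t$ and $\bar r_s=\min_{t\ge s}r_t$. These sequences are nondecreasing, with suprema $\lambda$ and $\rho$. Let $P_s$ consist of the first $\bar l_s$ points of $F_s$, and let $Q_s$ consist of its last $\bar r_s$ points. Then $P_s\cap Q_s=\emptyset$.

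Whatever the value of $X(n_t)$, the insertion at stage $t$ occurs after the first $l_t$ points and before the last $r_t$ points of $F_t$. So $P_s$ is an initial segment, and $Q_s$ a final segment, of every $F_t$ with $t\ge s$, and hence of $A^X$. It follows that $P_s\subseteq P_{s+1}$ and $Q_s\subseteq Q_{s+1}$.

Thus $P=\bigcup_sP_s$ is an initial segment of $A^X$ of type $\lambda$, and $Q=\bigcup_sQ_s$ is a final segment of type $\rho^*$. They are disjoint. It remains to show that they cover $A^X$.

Suppose that $X(n_u)=0$ and $u$ is $0$-good. Then $\bar r_u=r_u$, so the last $r_u$ points of $F_u$ lie in $Q$. The insertion at stage $u$ occurs to the right of all the other points of $F_u$. Those points therefore form an initial segment of $F_{u+1}$ of size less than $N_u$. Since $\bar l_{u+1}\ge N_u$, they lie in $P_{u+1}$. Hence $F_u\subseteq P\cup Q$.

Symmetrically, $F_u\subseteq P\cup Q$ if $X(n_u)=1$ and $u$ is $1$-good. By hypothesis, one of these cases holds for arbitrarily large $u$. ∎

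The next lemma supplies good stages.

**Lemma 2.** *Let $s_0<s_1<\cdots$ be stages and let $c\in2^\omega$. Write $(a_k,d_k)=(l_{s_k},r_{s_k})$. Suppose that for every $k$:*

- **(R1)** $n_{s_k}=k$;
- **(R2)** *$(a_{k+1},d_{k+1})$ equals $(N_{s_k},d_k)$ if $c(k)=0$, and equals $(a_k,N_{s_k})$ if $c(k)=1$;*
- **(R3)** *$l_s\ge a_{k+1}$ and $r_s\ge d_{k+1}$ for all $s>s_k$.*

*Then $\lambda=\sup_ka_k$ and $\rho=\sup_kd_k$. Moreover, if $X\not\le_Tc$, then infinitely many stages $u$ are $X(n_u)$-good.*

*Proof.* Since $a_k,d_k<N_{s_k}$, (R2) shows that $(a_k)$ and $(d_k)$ are nondecreasing. They are subsequences of $(l_s)$ and $(r_s)$, so (R3) gives the formulas for $\lambda$ and $\rho$.

By (R2) and (R3), stage $s_k$ is $c(k)$-good. If $X(k)=1-c(k)$ for almost all $k$, then $X\le_Tc$. So if $X\not\le_Tc$, there are infinitely many $k$ with $X(n_{s_k})=X(k)=c(k)$. ∎

The sequence $1-c$ is the prediction described in the introduction.

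## 3. Defeating an array of orders

An *array* is a family $(M_{i,t})_{i,t\in\omega}$ of finite, possibly empty, linear orders on subsets of $\omega$, such that $M_{i,t}$ is a suborder of $M_{i,t+1}$. Write $M_i=\bigcup_tM_{i,t}$. The array is *$C$-computable* if $C$ computes a canonical index of $M_{i,t}$ from $(i,t)$.

A schedule *defeats the array over $C$* if both of the following hold.

- **(D1)** For every $X\not\le_TC$, infinitely many stages $u$ are $X(n_u)$-good.
- **(D2)** If some $M_i$ is infinite, then for the least such $i$, some point of $M_i$ has at least $\lambda$ predecessors and at least $\rho$ successors.

Here predecessors and successors need not be immediate, and "at least $\omega$" means infinitely many.

In $\lambda+\rho^*$, every point of the first summand has fewer than $\lambda$ predecessors, and every point of the second has fewer than $\rho$ successors. So the order $M_i$ in (D2) is not isomorphic to $\lambda+\rho^*$.

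**Proposition 3.** *Let $C$ be any set. From an index of a $C$-computable array, one can compute an index of a $C$-computable schedule that defeats it over $C$.*

*Proof.* There is one strategy for each $i$. A strategy is either idle or holds data $(b,l,r)$ and a counter $k$. Initially all strategies are idle. Let $u(i,s)$ be the last stage before $s$ at which some strategy $j\le i$ acted, or $0$ if there is no such stage.

**Construction at stage $s$.** Look for the least $i<s$ such that

$$|M_{i,s}|>2N,\qquad\text{where }N=N_{u(i,s)} .$$

If there is none, no strategy acts, and $(l_s,r_s,n_s)$ is the *default* triple $(N_{s-1},N_{s-1},0)$. Otherwise strategy $i$ *acts*, by one of two rules.

- **(a)** If it is idle, let $b$ be the $(N+1)$st point of $M_{i,s}$ from the left. Set $l=r=N$ and $k=0$.
- **(b)** If it is not idle, keep $b$ and increase $k$ by one. If $b$ has at least $N$ predecessors in $M_{i,s}$, set $l=N$ and keep $r$. Otherwise $b$ has at least $N$ successors, by the pigeonhole principle. In that case set $r=N$ and keep $l$.

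Let $(l_s,r_s,n_s)$ be the resulting triple $(l,r,k)$, and make all strategies $j>i$ idle.

**Verification.** Since $u(i,s)\le s-1$, this defines a schedule. It is $C$-computable uniformly in the array. Whenever strategy $i$ holds $(b,l,r)$, the point $b$ has at least $l$ predecessors and at least $r$ successors in $M_i$.

We use the following observation.

> **(∗)** If strategy $i$ acts at stage $u$, and no strategy $j\le i$ acts at a given stage $s>u$, then $l_s,r_s\ge N_u$.

This is clear for the default triple. Otherwise some $j>i$ acts at $s$. Strategy $j$ was made idle at $u$, so each of its current values $l,r$ was assigned at some stage $s'>u$. The value assigned was $N_{u(j,s')}\ge N_u$. This proves (∗).

If strategy $i$ acts at $u$ and acts again later, then $|M_i|>2N_u$. So if $M_i$ is finite, strategy $i$ acts only finitely often.

*Case 1: every $M_i$ is finite.* Then (D2) is vacuous. Given a stage $v$, we find $u\ge v$ such that $l_s,r_s\ge N_u$ for all $s>u$.

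If no strategy acts at a stage $\ge v$, take $u=v$. Otherwise let $i$ be the least strategy that acts at such a stage, let $u$ be its last action, and apply (∗). In either case $u$ is both $0$-good and $1$-good. This proves (D1).

*Case 2: $i$ is least with $M_i$ infinite.* The strategies $j<i$ act only finitely often. Strategy $i$ acts infinitely often, since otherwise $u(i,s)$ would be eventually constant while $|M_{i,s}|\to\infty$.

Let $s_0<s_1<\cdots$ list the stages at which $i$ acts after all strategies $j<i$ have finished acting. Rule (a) applies at $s_0$, and rule (b) applies at every $s_{k+1}$. So $b$ is fixed from $s_0$ on, and (R1) holds.

We have $u(i,s_{k+1})=s_k$. Put $c(k)=0$ if the action at $s_{k+1}$ resets $l$, and $c(k)=1$ if it resets $r$. Then (R2) holds. In particular, $a_k=l_{s_k}$ and $d_k=r_{s_k}$ are nondecreasing in $k$.

For (R3), let $s>s_k$. If $s=s_m$ for some $m$, then $m\ge k+1$ and monotonicity applies. Otherwise (∗) gives
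$$l_s,r_s\ge N_{s_k}\ge\max(a_{k+1},d_{k+1}).$$

Finally, $c\le_TC$, using $i$ and $s_0$ as parameters. Lemma 2 gives (D1). For every $k$, the point $b$ has at least $a_k$ predecessors and at least $d_k$ successors in $M_i$. So the formulas for $\lambda$ and $\rho$ in Lemma 2 give (D2). ∎

## 4. Proofs of Theorems A and B

**Proposition 4.** *Let $C$ and $Y$ be sets. Suppose that from an index of any $C$-computable array, one can compute an index of a $Y$-computable schedule that defeats it over $C$. Then there is an order $L$ of the form (1) such that:*

1. *for every $X\not\le_TC$, $L$ has an $(X\oplus Y)$-computable copy, uniformly in $X$;*
2. *$L$ has no $C$-computable copy.*

*Proof.* **The opposing orders.** Let $\Psi_e$ be the $e$th Turing functional. Given $e$ and $t$, let $m\le t$ be greatest such that $\Psi_e^C$ halts within $t$ steps on all pairs from $\{0,\dots,m-1\}$ and defines a linear order on that set. Call this finite order $K_{e,t}$, and put $K_e=\bigcup_tK_{e,t}$. Every $C$-computable linear order on $\omega$ is some $K_e$.

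**Frames.** An *$e$-frame* in a linear order is a tuple

$$x_1<\dots<x_{2e+1}<p<q<y_1<\dots<y_{2e+3}$$

such that

- $\{x_1,\dots,x_{2e+1}\}$ and $\{y_1,\dots,y_{2e+3}\}$ are blocks;
- $p$ has no immediate predecessor, and $q$ has no immediate successor.

The *interval* of the frame is $[p,q]$.

A finite increasing tuple forms a block exactly when its consecutive entries are adjacent, its first entry has no immediate predecessor, and its last has no immediate successor. Adjacency is a universal condition. Having no immediate predecessor is the $\forall\exists$ condition $\forall y\,(y<x\to\exists z\;y<z<x)$, and similarly for successors.

List all tuples in $\omega^{4e+6}$ effectively. By the preceding paragraph, the statement "the $i$th tuple lies in $K_e$ and is an $e$-frame of $K_e$" is $\Pi^0_2(C)$, uniformly in $e$ and $i$. Write it as $\forall m\,\exists w\,R(e,i,m,w)$ with $R\le_TC$. Let

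$$g(e,i,t)=\max\{m\le t:\ \forall m'<m\ \exists w\le t\ R(e,i,m',w)\}.$$

This function is nondecreasing in $t$. It is unbounded in $t$ exactly when the $i$th tuple is an $e$-frame of $K_e$.

Let $p,q$ be the entries of the $i$th tuple in positions $2e+2$ and $2e+3$. If $p,q\in K_{e,g(e,i,t)}$ and $p<q$ there, let $M^e_{i,t}$ be the interval $[p,q]$ of that finite order. Otherwise let $M^e_{i,t}$ be empty. This is a $C$-computable array, uniformly in $e$, and it has the following property.

> **(†)** If the $i$th tuple is an $e$-frame of $K_e$, then $M^e_i$ is its interval. Otherwise $M^e_i$ is finite.

**The order $L$.** Uniformly in $e$, obtain a $Y$-computable schedule that defeats $(M^e_{i,t})$ over $C$. Let $\lambda_e,\rho_e$ be its limits, and let $A_e^X$ be the order it builds from $X$. Put $A_e=\lambda_e+\rho_e^*$.

By (D1) and Lemma 1, $A^X_e\cong A_e$ for every $X\not\le_TC$. In particular $A_e$ is infinite, so at least one of $\lambda_e,\rho_e$ is $\omega$. Define $L$ by (1). The order

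$$\sum_{e\in\omega}\bigl((2e+1)+\zeta+A_e^X+\zeta\bigr)$$

has a presentation on $\omega$ that is uniformly computable from $X\oplus Y$. It is isomorphic to $L$ whenever $X\not\le_TC$. This proves the first assertion.

**The frames of $L$.** Each of the five summands in each term of (1) is finite or has type $\omega$, $\omega^*$ or $\zeta$. At each boundary between consecutive summands, either the left one has no last point or the right one has no first point. So these summands are exactly the blocks of $L$.

The finite values of $\lambda_j$ and $\rho_j$ are even. Hence, for each $e$, the displayed summand $2e+1$ is the only block of that size.

It follows that in any $e$-frame of $L$, the points $p,q$ lie in the segment $\zeta+A_e+\zeta$ of the $e$th term. Every point of $\zeta$ has both immediate neighbours, so $p,q\in A_e$. Also, $p$ is the first point of its block and $q$ is the last point of its block.

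The order $A_e$ has exactly two blocks. If $[p,q]$ is infinite, then $p$ and $q$ lie in different blocks, so $p=\min A_e$ and $q=\max A_e$. Conversely, these two points do give an $e$-frame. We have shown:

> **(‡)** $L$ has exactly one $e$-frame with an infinite interval, and that interval is $A_e$.

**Diagonalization.** Suppose $K_e\cong L$. By (†) and (‡), exactly one $M_i^e$ is infinite, and it is isomorphic to $\lambda_e+\rho_e^*$. This contradicts (D2). So $L$ has no $C$-computable copy. ∎

**Proof of Theorem A.** Apply Propositions 3 and 4 with $C=Y=\emptyset$. ∎

For Theorem B we use the theorem of Downey and Knight [DK] (see also [D]) in its relativized form. Let $J(L)=(\eta+2+\eta)\cdot L$, the result of replacing each point of $L$ by $\eta+2+\eta$.

> *For every countably infinite linear order $L$ and every set $X$, the order $J(L)$ has an $X$-computable copy if and only if $L$ has an $X'$-computable copy.*

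**Proof of Theorem B.** Apply Propositions 3 and 4 with $C=Y=\emptyset^{(n)}$. We obtain an order $L$ such that a set $Z\ge_T\emptyset^{(n)}$ computes a copy of $L$ exactly when $Z>_T\emptyset^{(n)}$.

By $n$ applications of the Downey–Knight theorem, $X$ computes a copy of $J^n(L)$ exactly when $X^{(n)}$ computes a copy of $L$. This holds exactly when $X^{(n)}>_T\emptyset^{(n)}$. ∎

## 5. Proof of Theorem C

Fix a low c.e. set $C$. By Proposition 4 with $Y=\emptyset$, it suffices to prove the following.

**Proposition 5.** *From an index of a $C$-computable array, one can compute an index of a computable schedule that defeats it over $C$.*

*Proof.* We run the construction of Proposition 3 on approximations to $C$. Mistaken actions are retracted, and Robinson's guessing method (see [So, Chapter XI]) keeps their number under control.

Fix a computable enumeration $(C_s)$ of $C$, and let $\Gamma^C(i,t)=M_{i,t}$. Call a binary string $\sigma$ *correct* if $\sigma\prec C$. Suppose $\sigma\prec C_s$. If $\sigma$ is correct, then $\sigma\prec C_t$ for all $t\ge s$. Otherwise $\sigma\not\prec C_t$ for all large $t$.

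**Tests.** The statement "$W_j$ contains a correct string" is $\Sigma^0_1(C)$. Since $C$ is low, its truth value is $\lim_th(j,t)$ for some computable $\{0,1\}$-valued function $h$.

During the construction we enumerate *test sets* $V_0,V_1,\dots$ of strings. By the recursion theorem with parameters, we may use a computable function $f$ with $V_p=W_{f(p)}$, obtained uniformly from $\Gamma$.

To *test* $\sigma\prec C_s$ with $V_p$ at stage $s$, first enumerate $\sigma$ into $V_p$. Then find the least $t\ge s$ such that $\sigma\not\prec C_t$ or $h(f(p),t)=1$. Such a $t$ exists: the first alternative eventually holds if $\sigma$ is incorrect, and the second if it is correct. The test *accepts* if $\sigma\prec C_t$. We have:

- **(T1)** A correct string is always accepted.
- **(T2)** If $V_p$ never receives a correct string, then tests with $V_p$ accept at only finitely many stages.

**Construction.** Each strategy keeps a finite stack of *records* $(\sigma,b,l,r)$, at heights $0,1,\dots$, resting on a *base*. Initially all stacks are empty. Each base and each record owns a test set, chosen fresh when it is created. To *initialize* a strategy is to discard its stack and give it a new base. The *top* of a stack is its highest record, or its base if it is empty. Define $u(i,s)$ as before.

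At stage $s$, examine $i=0,\dots,s-1$ in order, stopping as soon as one acts.

1. If some record of $i$ has $\sigma\not\prec C_s$, delete the lowest such record and all records above it. This counts as an action.
2. Otherwise put $N=N_{u(i,s)}$. Look for the least $t\le s$ such that $\Gamma^{C_s}(i,t)$ converges within $s$ steps to a finite linear order $M$ with more than $2N$ points. If the stack is nonempty, also require that $M$ contain the point $b$ of the top record.

   If there is such a $t$, let $\sigma$ be $C_s$ restricted to the use of this computation. Test $\sigma$ with the test set of the top. If the test accepts, strategy $i$ acts by pushing a record $(\sigma,b,l,r)$. If the stack was empty, $(b,l,r)$ is given by rule (a). Otherwise it is given by rule (b), applied to the top record. In both rules, $M$ replaces $M_{i,s}$.

When $i$ acts, initialize all $j>i$. If some strategy acts and its stack is nonempty afterwards, let $(l_s,r_s,n_s)$ consist of the entries $l,r$ of its top record and the height of that record. In all other cases use the default triple.

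**Verification.** This is a computable schedule, and (∗) holds with the same proof.

A record created at stage $t$ has $l,r\le N_{t-1}$. Any record later placed on it uses $N\ge N_t$. Hence $l$ and $r$ are nondecreasing up each stack.

Call a record *permanent* if it is never deleted or discarded.

*Claim. Suppose the strategies $j<i$ act only finitely often. If $M_i$ is finite, then $i$ acts only finitely often. If $M_i$ is infinite, then $i$ has a permanent record at every height.*

Work after the last initialization of $i$. A record is then permanent exactly when its string and the strings of all records beneath it are correct. If there are infinitely many permanent records, they occupy all heights and witness $|M_i|>2N$ for unboundedly large $N$. So $M_i$ is infinite in that case.

Suppose instead that there are only finitely many permanent records. Let $R$ be the highest one, or the base if there are none. No correct string is ever tested with the test set of $R$, since by (T1) this would put a permanent record on $R$.

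By (T2), only finitely many records are placed directly on $R$. Each is eventually deleted, along with everything above it. So from some stage on, $R$ is the top, $i$ does not act, and $N$ is constant.

If $M_i$ were infinite, there would be a least $t$ such that $M_{i,t}$ meets the requirements of step 2. Here we use that if $R$ is a record, its point $b$ came from a correct computation and so belongs to $M_i$. At all large stages, the computations $\Gamma^{C_s}(i,t')$ for $t'\le t$ are the true ones. A correct string would then be tested with the test set of $R$, a contradiction. So $M_i$ is finite. This proves the Claim.

If every $M_i$ is finite, then by induction every strategy acts only finitely often. Case 1 of Proposition 3 applies unchanged.

Otherwise let $i$ be least with $M_i$ infinite. By the Claim, the strategies $j<i$ act only finitely often, and $i$ has permanent records $R_0,R_1,\dots$, where $R_k$ has height $k$. Let $R_k$ be created at stage $t_k$, with entries $(l,r)=(a_k,d_k)$.

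Let $s_k$ be the last stage before $t_{k+1}$ at which $i$ acts. Then $t_k\le s_k<t_{k+1}$. The stack does not change between stages $s_k$ and $t_{k+1}$, so its top at the end of stage $s_k$ is $R_k$. Therefore

$$(l_{s_k},r_{s_k},n_{s_k})=(a_k,d_k,k),$$

which gives (R1).

Put $c(k)=0$ if the creation of $R_{k+1}$ resets $l$, and $c(k)=1$ otherwise. Since $u(i,t_{k+1})=s_k$, (R2) holds.

For (R3), let $s>s_k$. If $i$ acts at $s$, then $s\ge t_{k+1}$, and the top after that action is $R_{k+1}$ or a record above it. Monotonicity along the stack gives $l_s\ge a_{k+1}$ and $r_s\ge d_{k+1}$. If $i$ does not act at $s$, the same inequalities follow from (∗).

Given the last stage at which $i$ is initialized, $C$ can decide which later records of $i$ are permanent. Hence $c\le_TC$, and Lemma 2 gives (D1).

All the $R_k$ have the same point $b$ and come from correct computations. So $b$ has at least $a_k$ predecessors and at least $d_k$ successors in $M_i$, for every $k$. Lemma 2 now gives (D2). ∎

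This completes the proof of Theorem C.

## References

[CE] P. Cholak and R. Epstein, *Computably enumerable sets that are automorphic to low sets*, arXiv preprint, October 2015.

[CH] G. Crittenden and M. Harrison-Trainor, *On the Borel completeness of torsion-free abelian groups and a Slaman-Wehner degree spectrum*, arXiv:2610.05451 (2026).

[D] R. Downey, *Computability theory and linear orderings*, in Handbook of Recursive Mathematics, Vol. 2, North-Holland, 1998, 823–976.

[DJS] R. Downey, C. Jockusch and P. Schupp, *Asymptotic density and computably enumerable sets*, J. Math. Log. 13 (2013), 1350005.

[DK] R. Downey and J. Knight, *Orderings with $\alpha$th jump degree $\mathbf 0^{(\alpha)}$*, Proc. Amer. Math. Soc. 114 (1992), 545–552.

[FHKKM] A. Frolov, V. Harizanov, I. Kalimullin, O. Kudinov and R. Miller, *Spectra of high$_n$ and non-low$_n$ degrees*, J. Logic Comput. 22 (2012), 755–777.

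[GKLT] N. Greenberg, A. Kach, S. Lempp and D. Turetsky, *Computability and uncountable linear orders II: degree spectra*, J. Symb. Log. 80 (2015).

[GMS] N. Greenberg, A. Montalbán and T. Slaman, *Relative to any non-hyperarithmetic set*, J. Math. Log. 13 (2013); arXiv:1110.1907.

[JS] C. Jockusch and R. Soare, *Degrees of orderings not isomorphic to recursive linear orderings*, Ann. Pure Appl. Logic 52 (1991), 39–64.

[Ka] I. Kalimullin, *Spectra of degrees of some structures*, Algebra and Logic 46 (2007), 399–408.

[Kn] J. Knight, *Degrees coded in jumps of orderings*, J. Symb. Log. 51 (1986), 1034–1042.

[M] R. Miller, *The $\Delta^0_2$-spectrum of a linear order*, J. Symb. Log. 66 (2001), 470–486.

[Sl] T. Slaman, *Relative to any nonrecursive set*, Proc. Amer. Math. Soc. 126 (1998), 2117–2122.

[So] R. Soare, *Recursively Enumerable Sets and Degrees*, Springer, 1987.

[W] S. Wehner, *Enumerations, countable structures and Turing degrees*, Proc. Amer. Math. Soc. 126 (1998), 2131–2139.
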